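# Uniform two-sided estimates for Green's functions and heat kernels in arbitrarily perforated domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dirichlet heat kernel and Green's function of $-\operatorname{div}(A\nabla)+V$ are estimated from above and below for every open set in $\mathbb R^n$ and every locally bounded $V\ge0$. The upper and lower bounds have the same form, governed by the geodesics of one explicit weight built from local capacities. All constants, including those in the exponents, depend only on the dimension and the ellipticity.

## 1. Introduction

Maz'ya and Movchan [1] found asymptotic representations of Green's function in a domain with a small hole which hold for all positions of the two points. They later treated clouds of well separated holes [2]. In these special geometries, their formulae answer a general question: by how much does a closed set diminish the fundamental solution between two given points?

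For sets of arbitrary shape, capacity decides the regularity of a boundary point [3] and the order of the lowest eigenvalue [4]. The pointwise bounds known in comparable generality are one-sided. They include Maz'ya's upper bound by the Wiener integral [5], its extension to potentials [6], the lower bounds of [7], and the decay estimates given by the landscape function [8]. Matching bounds have needed additional structure: a uniformly fat complement [9], an inner uniform domain [10], a scale-invariant Kato condition on the potential [11–13], or regular growth of the potential [14].

This paper gives matching bounds with no such hypotheses. In the simplest case the result reads as follows. For any closed $F\subset\mathbb R^3$, Green's function of $-\Delta$ in $\mathbb R^3\setminus F$ satisfies
$$\frac{e^{-Cd(x,y)}}{4\pi|x-y|}\le G(x,y)\le\frac{e^{-cd(x,y)}}{4\pi|x-y|}.$$
Here $c,C$ are absolute constants, and $d$ is the distance in $\mathbb R^3\setminus F$ for the metric $m|dz|$, where
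$$m(z)\asymp\int_0^\infty\operatorname{cap}\big(F\cap\bar B(z,r)\big)\frac{dr}{r^3}.$$
For one ball of radius $\varepsilon$ at the origin and $|x|,|y|\ge2\varepsilon$, this gives $d\asymp\varepsilon|x-y|/(|x||y|)$, the relative size of the correction in [1, Corollary 1(a)].

After two preparatory sections, we treat the heat kernel in Section 4 and Green's function in Sections 5 and 6. To my knowledge these estimates are new even for the Laplacian. Section 7 derives a comparison of different operators up to the boundary, and a criterion for the Hölder continuity of Green's function. Carleson and Totik [15] obtained such a criterion under additional hypotheses, for instance a cone condition.

The estimates determine the exponent only up to a constant factor, so they do not replace the formulae of [1] where those apply. This loss is unavoidable for a weight independent of $A$, since the decay rate at the vertex of a cone changes with $A$.

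Several ideas are borrowed. The action $S_t$ below has the form used by Li and Yau [16], with $m^2$ in place of $V$. Sorting cubes by capacity on all scales comes from Sznitman's method of enlargement of obstacles [17]. The weight in Lemma 6 plays the part of Ancona's strong barrier [9]. The count of bisections in Section 4 is a one-dimensional version of an estimate in [18].

We use the following notation. The set $\Omega\subset\mathbb R^n$, $n\ge1$, is open, and the Borel function $V\ge0$ is locally bounded in $\Omega$. The matrix $A$ is real, symmetric and measurable on $\mathbb R^n$, with $\Lambda^{-1}I\le A\le\Lambda I$. The operator $H=-\operatorname{div}(A\nabla)+V$ is defined by closing its form from $C_0^\infty(\Omega)$. Its heat kernel, extended by zero, is $p_t$, and $G=\int_0^\infty p_t\,dt$. For $\Omega=\mathbb R^n$ and $V=0$ we write $p^0_t$ and $\Gamma$. Positive constants $c,C$, and those implicit in $\asymp$, depend only on $n$ and $\Lambda$.

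With $e(v)=|\nabla v|^2+Vv^2$, the local capacity and the weight are
$$\kappa(z,r)=\inf_{v\in C_0^\infty(\Omega)}\frac1{|B(z,r)|}\int_{B(z,r)}\big((1-v)^2+r^2e(v)\big),\qquad m(z)=\int_0^\infty\kappa(z,r)\frac{dr}{r^2}.\tag{1}$$
The function $\kappa$ is upper semicontinuous, and $0\le\kappa\le1$. We put
$$d(x,y)=\inf_\gamma\int_\gamma m\,|dz|,\qquad S_t(x,y)=\inf_\gamma\int_0^t\big(|\dot\gamma|^2+m(\gamma)^2\big)\,ds.$$
The infima are over Lipschitz curves in $\Omega$ from $x$ to $y$, and $\inf\emptyset=\infty$. None of these quantities involves $A$. We write $d_\rho$ for the distance with $m+1/\rho$ in place of $m$, and $|\gamma|$ for Euclidean length. The Wiener integrals are
$$W(z;r,R)=\int_r^R\kappa(z,s)\frac{ds}s,\qquad W(z,R)=W(z;0,R),\qquad \widetilde W(z,R)=\int_0^\infty\kappa(z,s)\min\{s,R\}\frac{ds}{s^2}.$$
Clearly $W\le\widetilde W\le W+1$ and $W(z,R)\le Rm(z)$.

## 2. Local capacity and absorption

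**Lemma 1.** *(i) If $B(z',r')\subset B(z,r)$, then*
$$\kappa(z',r')\le(r/r')^n\kappa(z,r).\tag{2}$$
*In particular, $cW(z;r/4,r)\le\kappa(z,r)\le CW(z;r,2r)$.*

*(ii) For $v\in C_0^\infty(\Omega)$,*
$$\kappa(z,r)\int_{B(z,r)}v^2\le Cr^2\int_{B(z,r)}e(v).\tag{3}$$

*(iii) For $|z-z'|\le r\le R$,*
$$W(z';r,R)\le W(z;r,R)+C_1|z-z'|/r.\tag{4}$$
*In $\Omega$, the function $W(\cdot,R)$ is continuous and $m$ is locally bounded.*

*(iv) If a curve $\gamma$ starts at $x$ and reaches distance $R$ from $x$, then $\widetilde W(x,R)\le C\int_\gamma m$.*

*(v) If $V=0$ and $n\ge3$, then $m(z)\asymp\int_0^\infty\operatorname{cap}(\bar B(z,r)\setminus\Omega)\,r^{-n}dr$.*

**Proof.** Part (i) follows from (1). For (ii), let $\bar v$ be the mean of $v$ over the ball $B$. Testing (1) with $v/\bar v$, if $\bar v\ne0$, gives $\kappa|B|\bar v^2\le\int_B((v-\bar v)^2+r^2e(v))$. Now use Poincaré's inequality.

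For (iii), let $\epsilon=|z-z'|$. By (2),
$$\frac{\kappa(z',s)}s\le\frac{\kappa(z,s+\epsilon)}{s+\epsilon}+\frac{C\epsilon}{s^2}\qquad(s\ge r),$$
and integration gives (4). The other assertions follow because $\kappa(z,r)=O(r^2)$ locally uniformly in $\Omega$.

For (iv), a piece of $\gamma$ of length $\min\{r,R\}$ lies in $\bar B(x,r)$, where $\kappa(\cdot,2r)\ge2^{-n}\kappa(x,r)$. Integrate against $r^{-2}dr$.

For (v), cut-off functions and Sobolev's inequality give
$$c\operatorname{cap}(\bar B(z,r/2)\setminus\Omega)\le r^{n-2}\kappa(z,r)\le C\operatorname{cap}(\bar B(z,2r)\setminus\Omega).\qquad\Box$$

Let $X$ be the diffusion in $\mathbb R^n$ generated by $\operatorname{div}(A\nabla)$, and let $\tau(z,R)$ be its exit time from $B(z,R)$. We quote the following classical facts (see [19]). The process is continuous and strong Markov. Its density is symmetric and satisfies Aronson's bounds
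$$ct^{-n/2}e^{-C|x-y|^2/t}\le p_t^0(x,y)\le Ct^{-n/2}e^{-c|x-y|^2/t}.\tag{5}$$
Moreover,
$$P_a(\tau(z,R)>t)\le Ce^{-ct/R^2},\qquad P_z(\tau(z,R)\le t)\le Ce^{-cR^2/t}.\tag{6}$$
For $a\in B(z,R)$, $E\subset B(z,R)$ and $R^2/10\le t\le R^2$,
$$P_a(X_t\in E,\ \tau(z,2R)>t)\ge cR^{-n}|E|.\tag{7}$$
Nonnegative $X$-harmonic functions satisfy Harnack's inequality.

We kill the particle when it is outside $\Omega$, and at rate $V(X_s)$ inside. The moment of killing is $\zeta$, and the trajectory is continued after $\zeta$. By the Feynman–Kac formula [20], $p_t(x,\cdot)$ is the density of $X_t$ on $\{\zeta>t\}$. Equivalently,
$$p_t(x,y)=\int 1_{\{X[0,t]\subset\Omega\}}\,e^{-\int_0^tV(X_s)ds}\,d\mathbb P^t_{x,y}.\tag{8}$$
Here $\mathbb P^t_{x,y}$ is the unnormalized bridge measure [21]. Its time reversal is $\mathbb P^t_{y,x}$, and up to a time $s<t$ it has density $p^0_{t-s}(X_s,y)$ with respect to $P_x$.

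The next lemma collects estimates of Wiener type.

**Lemma 2.** *For $|a-z|\le r\le R$,*
$$P_a(\zeta\le\tau(z,4r))\ge c\kappa(z,r),\tag{9}$$
$$P_a(\tau(z,2r)<\zeta\le\tau(z,4r))\le C\kappa(z,8r),\tag{10}$$
$$\int_{B(z,r)}P_b(\zeta\le\tau(z,R))\,db\le Cr^nW(z;r,8R).\tag{11}$$
*For $z\in\Omega$, with some $\alpha=\alpha(n,\Lambda)>0$,*
$$1-e^{-cW(z,R/4)}\le P_z(\zeta\le\tau(z,R))\le CW(z,8R),\tag{12}$$
$$P_z(\zeta>\tau(z,R))\le Ce^{-2\alpha W(z,R)},\qquad P_z(\zeta>R^2)\le Ce^{-\alpha W(z,R)}.\tag{13}$$

**Proof.** Write $B_s=B(z,s)$, $q_s(b)=P_b(\zeta\le\tau(z,s))$ and $\tau=\tau(z,2r)$. The functions $u_0(b)=E_b\tau$ and $u(b)=E_b\min\{\tau,\zeta\}$ solve $-\operatorname{div}(A\nabla u_0)=1$ in $B_{2r}$ and $Hu=1$ in $\Omega\cap B_{2r}$, with zero Dirichlet data. By (6), $u_0\le Cr^2$, and $u_0\ge cr^2$ on $\bar B_r$. The strong Markov property at $\zeta$ gives
$$cr^2q_r1_{B_r}\le u_0-u\le Cr^2q_{2r}.$$

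By Dirichlet's principle,
$$\int(u_0-u)=\inf_\phi\int\big(A\nabla(u_0-\phi)\cdot\nabla(u_0-\phi)+V\phi^2\big),$$
where $\phi$ runs over $C_0^\infty(\Omega\cap B_{2r})$ or over its closure in the form norm. For $\phi=u_0v$ with bounded $v\in H^1$, the equation for $u_0$ turns the last integral into
$$\int_{B_{2r}}\big(u_0^2(A\nabla v\cdot\nabla v+Vv^2)+u_0(1-v)^2\big).$$
Taking $v\in C_0^\infty(\Omega)$ shows that the infimum is at most $Cr^{n+2}\kappa(z,2r)$. Taking $v=\phi/u_0$, which can be mollified within $\Omega$, shows that it is at least $cr^{n+2}\kappa(z,r)$. Hence
$$\int_{B_r}q_r\le Cr^n\kappa(z,2r),\qquad\int_{B_{2r}}q_{2r}\ge cr^n\kappa(z,r).\tag{14}$$

The second inequality, (7) and the Markov property at time $r^2$ give (9). The function $f(b)=E_bq_{4r}(X_\tau)$ is $X$-harmonic in $B_{2r}$, is at most $q_{4r}$, and dominates the left side of (10). So Harnack's inequality and (14) give (10).

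Summing (10) over dyadic radii gives the upper bound in (12) and, with (14), also (11). Iterating (9) over the radii $4^{-j}R$ gives the lower bound in (12), and hence the first inequality in (13).

Finally, put $R'=R(1+W(z,R))^{-1/2}$. Then $W(z,R')\ge W(z,R)/2$, and
$$P_z(\zeta>R^2)\le P_z(\zeta>\tau(z,R'))+P_z(\tau(z,R')>R^2).$$
With (6), this gives the second inequality in (13) for small $\alpha$. $\Box$

## 3. Curves of small weighted length

Fix $D>0$ and a dyadic grid of closed cubes in which generation $j\ge0$ has diameter $2^{-j}D$. A cube $Q$ has centre $z_Q$ and diameter $r_Q$. Two cubes are *neighbours* if they intersect and their generations differ by at most one. A *chain* is a finite sequence of successive neighbours.

We call $Q$ *good* if $\kappa(z_Q,6r_Q)\le\delta_0$, and *bad* otherwise. The constant $\delta_0=\delta_0(n)$ is fixed in Lemma 3. Put
$$\kappa^*(Q)=r_Q\int_{r_Q}^\infty\kappa(z_Q,s)\frac{ds}{s^2}\le1.$$
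By (2) and summation of a geometric series,
$$\sum_{Q\ni z}\kappa^*(Q)\le C\widetilde W(z,D).\tag{15}$$

**Lemma 3.** *Let $Q_0,\dots,Q_N$, $N\ge1$, be a chain of good cubes, and let $\eta>0$. There is a polygonal line $\gamma\subset\Omega$ with vertices $a_i\in Q_i$ such that*
$$\int_\gamma m\le\eta+C\sum_i\kappa^*(Q_i).$$
*The possible last vertices fill at least half of $Q_N$.*

**Proof.** Let $Q=Q_i$, $Q'=Q_{i+1}$, $r=r_Q$ and $B_s=B(z_Q,s)$. Then $Q\cup Q'\subset B_{3r}$. Write $m=m'+m''$, where $m'$ is the part of the integral in (1) over $(0,r)$. By (2), $m''\le C\kappa^*(Q)/r$ in $B_{3r}$.

Put $\beta=\kappa(z_Q,6r)+\eta'$ with a small $\eta'\in(0,\delta_0)$. Choose $v\in C_0^\infty(\Omega)$ for which the mean in (1) over $B_{6r}$ is less than $\beta$. For $|b-b'|<s\le r$ we have $\kappa(b,s)\le2^n\kappa(b',2s)$. Averaging in $b'$ and applying (3) to the balls $B(b',2s)$, we get
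$$\int_{B_{3r}}v(b)^2\kappa(b,s)\,db\le Cs^2\int_{B_{6r}}e(v).$$
Consequently $\int_{B_{3r}}v^2m'\le Cr^{n-1}\beta$.

For $f\ge0$, the mean of $\int_{[a,b]}f$ over $(a,b)\in Q\times Q'$ is at most $Cr^{1-n}\int_{B_{3r}}f$. To see this, change variables in the more distant endpoint on each half of the segment. Apply this to $f=v^2m'$ and $f=|\nabla v|^2$, and note that
$$\sup_{[a,b]}(1-v)^2\le2(1-v(a))^2+Cr\int_{[a,b]}|\nabla v|^2.$$
Both $\sup_{[a,b]}(1-v)^2$ and $\int_{[a,b]}v^2m'$ therefore have mean at most $C\beta$.

Fix $\delta_0$ small. By Chebyshev's inequality, outside an exceptional set occupying at most $1/8$ of $Q\times Q'$, we have $v\ge1/2$ on $[a,b]$ and $\int_{[a,b]}m'\le C\beta$. Such a segment lies in $\Omega$, and $\int_{[a,b]}m\le C(\kappa^*(Q)+\eta')$.

Call $a\in Q_i$ admissible if $(a,b)$ is exceptional for less than half of the points $b\in Q_{i+1}$. At least $3/4$ of $Q_i$ is admissible. Declare all of $Q_N$ admissible. We can then choose admissible points $a_0,a_1,\dots$ in turn, with no exceptional consecutive pair. $\Box$

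If $Q_0$ contains a given point of $\Omega$ and is small enough, that point can be joined to $a_0$ at arbitrarily small cost, because $m$ is locally bounded. The same holds at the other end.

**Lemma 4.** *Let a continuous path in $\Omega\cap\bar B(z,D)$ join $z$ to $z'$ and meet $N$ bad cubes. Then*
$$d_D(z,z')\le C\big(1+N+W(z,D)+W(z',D)\big).$$

**Proof.** Take $j_1$ so large that all cubes of generation at least $j_1-1$ meeting the path are good. Choose points $z=b_0,\dots,b_I=z'$ along the path, each closer to the next than the side of a cube of generation $j_1$. Let $Q(i,j_1)$ be a cube of that generation containing $b_i$, and let $Q(i,j)$ be its ancestor of generation $j$.

This attaches a cube to each lattice point of the rectangle $[0,I]\times[0,j_1]$. The four corners of each unit square carry mutual neighbours. Call a square good if all four cubes are good.

The edges which belong to exactly one good square form a graph with even degrees. This graph contains the side $j=j_1$. Delete that side. Its two endpoints are now the only vertices of odd degree, so the remaining graph connects them. Every vertex of a connecting path carries a good cube. It lies on one of the other three sides, or is a corner of a square which is not good.

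We thus obtain a chain of good cubes from $Q(0,j_1)$ to $Q(I,j_1)$, and we erase its loops. Each of its cubes contains $z$ or $z'$, or has generation $0$ and meets $\bar B(z,D)$, or is a neighbour of one of the $N$ bad cubes. There are at most $C(1+N)$ cubes of the last two kinds. By (15), the sum of $\kappa^*(Q)+r_Q/D$ over the chain has the required bound. It remains to apply Lemma 3. $\Box$

**Lemma 5.** *Let $k,\rho>0$ and $\theta\ge1$. Suppose that a curve $\gamma\subset\Omega$ from $x$ to $y$ satisfies $|\gamma|\ge k\rho/\theta$ and $\int_\gamma(m+1/\rho)\le\theta k$. Then $S_{k\rho^2}(x,y)\le3\theta^4k$.*

**Proof.** Traverse $\gamma$ with speed $\theta(m+1/\rho)$. This takes time at most $\rho|\gamma|/\theta\le k\rho^2$, and the action is at most $2\theta^2k$. Spend the remaining time at a point of $\gamma$ where $m\le\theta^2/\rho$. $\Box$

## 4. The heat kernel of an arbitrary domain

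Fix $\rho>0$ and put $h=W(\cdot,\rho)$. Let $J$ and $L$ be large constants. For $z\in\Omega$, let $D$ be the largest number in $(0,\rho]$ with $W(z,D)\le J$. For the process started at $z$, let $\sigma$ be the first time at which one of the equalities
$$\text{(a) }h(X_s)=h(z)+J,\qquad\text{(b) }|X_s-z|=D,\qquad\text{(c) }d_\rho(z,X_s)=L$$
holds. We put $\sigma=\infty$ if none holds before the process leaves $\Omega$.

**Lemma 6.** *There are constants $J,L$ and an integer $K$, depending only on $n$ and $\Lambda$, such that*
$$E_z\big[e^{-K\sigma/\rho^2-\alpha(h(X_\sigma)-h(z))};\ \sigma<\zeta\big]\le e^{-1}.\tag{16}$$

**Proof.** By (4), every point $a$ visited up to time $\sigma<\zeta$ satisfies $W(a;D,\rho)\ge h(z)-J-C_1$. Since also $h(a)\le h(z)+J$, we get
$$e^{-\alpha(h(a)-h(z))}\le Ce^{\alpha J},\qquad W(a,D)\le2J+C_1.\tag{17}$$

Case (a) contributes at most $e^{-\alpha J}$ to (16). In case (b) with $D<\rho$ we have $W(z,D)=J$, so the contribution is at most $Ce^{-\alpha J}$ by (13) and (17). Fix $J$ so that both bounds are less than $1/10$. In case (b) with $D=\rho$, the contribution is at most $Ce^{\alpha J}E_ze^{-K\tau(z,\rho)/\rho^2}$. By (6), this is less than $1/10$ for large $K$.

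It remains to treat (c). Let $\mathcal F$ be the family of bad cubes, in the grid of Section 3, which contain a point $a$ with $W(a,D)\le2J+C_1$. We claim that the balls $\bar B(z_Q,24r_Q)$, $Q\in\mathcal F$, have bounded overlap.

Suppose that finitely many of them have a common point. At most $C$ come from each generation. Let $a$ be the point belonging to the smallest of these cubes. For each of the cubes, $B(z_Q,6r_Q)\subset B(a,55r_Q)$, so $\kappa(a,s)\ge c\delta_0$ for $55r_Q\le s\le110r_Q$. Each generation $j\ge7$ which occurs therefore contributes at least $c\delta_0$ to $W(a,D)$. This bounds the number of generations and proves the claim.

Let $T_Q$ be the hitting time of $Q$. By (9) and the strong Markov property,
$$c\delta_0\,P_z(T_Q<\zeta)\le P_z\big(\zeta<\infty,\ X_\zeta\in\bar B(z_Q,24r_Q)\big).$$
The bounded overlap gives $\sum_{Q\in\mathcal F}P_z(T_Q<\zeta)\le C$.

In case (c), Lemma 4 and (17) show that the path has met at least $cL-C$ bad cubes, all of them in $\mathcal F$. The probability that this happens before $\zeta$ is at most $C/(cL-C)$. So case (c) also contributes less than $1/10$ when $L$ is large. $\Box$

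**Lemma 7.** *There is $\delta_1=\delta_1(n,\Lambda)>0$ with the following property. Let $0<r\le R$, $W(z;r,16R)\le\delta_1$ and $R^2/10\le s\le R^2$. Let the sets $E\subset B(z,r)$ and $E'\subset B(z,R)$ each occupy at least the fraction $6^{-n}/2$ of their ball. Then*
$$\int_E\int_{E'}p_s\ge cr^n.$$

**Proof.** The double integral is at least
$$\int_EP_a(X_s\in E',\ \tau(z,2R)>s)\,da-\int_{B(z,r)}P_a(\zeta\le\tau(z,2R))\,da.$$
By (7) and (11), this is at least $(c-C\delta_1)r^n$. $\Box$

We can now state the main result.

**Theorem 1.** *For all $t>0$ and all $x,y\in\Omega$,*
$$c\,t^{-n/2}e^{-CS_t(x,y)}\le p_t(x,y)\le C\,t^{-n/2}e^{-cS_t(x,y)}.\tag{18}$$

A heuristic explains the weight. By Lemma 2, a ball $B(z,r)$ absorbs the particle with probability about $\kappa(z,r)$. A route $\gamma$ crosses about $1/r$ such balls per unit length. Adding the losses over all dyadic $r$ suggests the survival probability $\exp(-\int_\gamma m)$. Waiting near $z$ means staying in a nearly transparent ball of radius about $1/m(z)$, which costs $m(z)^2$ per unit time.

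The proof follows.

**Proof of Theorem 1.**

*The upper bound.* Let $k\ge1$ be an integer, and define $\rho$ by $t=4k\rho^2$. Let $\sigma_j$ be the $j$-th iterate of the stopping time $\sigma$. By (16),
$$E_x\big[e^{-K\sigma_j/\rho^2-\alpha h(X_{\sigma_j})};\ \sigma_j<\zeta\big]\le e^{-j}.$$
Take $j=(2K+1)k$. Applying the second inequality in (13) at time $\sigma_j$, we obtain
$$P_x(\sigma_j\le t/2,\ \zeta>3t/4)\le Ce^{2Kk-j}=Ce^{-k}.$$

By (5), there is a constant $\beta$ with $E_ae^{-\beta|X_{\rho^2}-a|/\rho}\le e^{-1}$ for all $a$. Hence the inequality
$$\sum_{i=1}^{2k}|X_{i\rho^2}-X_{(i-1)\rho^2}|\ge k\rho/\beta\tag{19}$$
fails with probability at most $e^{-k}$. Call a path *regular* if $\sigma_j>t/2$ and (19) holds. This depends only on its first half.

Suppose that some path $X:[0,t]\to\Omega$ from $x$ to $y$ and its reversal are both regular. Between successive stopping times, a path stays within $d_\rho$-distance $L$ of its starting point. Therefore
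$$\sum_{i=1}^{4k}d_\rho(X_{(i-1)\rho^2},X_{i\rho^2})\le2L(j+4k)\le Ck.$$
Join these points in succession by almost shortest curves. The resulting curve has length at least $k\rho/\beta$, by (19). Lemma 5 then gives $S_t(x,y)\le C_2k$.

Consequently, if $C_2k<S_t(x,y)$, every path contributing to (8) is irregular or has an irregular reversal. The paths of the first kind contribute at most
$$E_x\big[p^0_{t/4}(X_{3t/4},y);\ X\text{ irregular},\ \zeta>3t/4\big]\le Ct^{-n/2}e^{-k}.$$
The same bound holds for the second kind. Take $k$ as large as possible. If no $k\ge1$ is available, use $p_t\le p_t^0$.

*The lower bound.* Fix a Lipschitz curve $\gamma:[0,t]\to\Omega$ from $x$ to $y$, and now let
$$k=1+\int_0^t\big(|\dot\gamma|^2+m(\gamma)^2\big)\,ds.$$
We must show that $p_t(x,y)\ge t^{-n/2}e^{-Ck}$.

Let $R=\max|\gamma-x|$. Lemma 1(iv) gives $W(x,R)\le Ck$. If $R<\sqrt t$, then (2) gives $W(x;R,\sqrt t)\le C\sqrt t\inf_\gamma m\le C\sqrt k$. The same applies to $y$, so
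$$W(x,\sqrt t)+W(y,\sqrt t)\le Ck.\tag{20}$$

*A partition of time.* Let $\delta$ be a small constant. Call a dyadic subinterval $I$ of $[0,t]$ *good* if
$$\int_{3I\cap[0,t]}|\dot\gamma|\le|I|^{1/2}\quad\text{and}\quad m(z_I)\le\delta|I|^{-1/2}\ \text{ for some }z_I\in\gamma(I).$$
Let $g=3\mathcal M\dot\gamma+m(\gamma)/\delta$, where $\mathcal M$ is the uncentred maximal function. On a bad interval $I$ we have $g>|I|^{-1/2}$. By the maximal theorem, the number $N$ of bad intervals satisfies
$$N=\int_0^t\sum_{\text{bad }I\ni s}|I|^{-1}\,ds\le2\int_0^tg^2\le Ck.$$

Begin with the partition of $(0,t)$ into the *initial* intervals $[s,2s]$ and $[t-2s,t-s]$, where $s=2^{-i}t$, $i\ge2$. Apply the following operations as long as possible.

1. Bisect a bad interval.
2. If two adjacent intervals differ by $l\ge3$ generations, bisect the longer one, then its half next to the common endpoint, and so on, $l$ times in all.

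Let $\Phi$ be the sum of $(l-1)_+$ over adjacent pairs, where $l$ is their difference of generations. Initially $\Phi=0$. The first operation is used at most $N$ times and raises $\Phi$ by at most $2$. The second lowers $\Phi$ by at least $l-2\ge l/3$. So the process stops after at most $7N$ bisections. In the final partition all intervals are good, adjacent lengths differ by a factor of at most $4$, and at most $Ck$ intervals are not initial.

*Propagation.* Write the final intervals as $I_i=[s_i,s_{i+1}]$, $i\in\mathbb Z$, with $s_0=t/2$. Put $r_i=|I_i|^{1/2}$ and $B_i=B(\gamma(s_i),r_i)$. Let $\mu_i$ be a median of $p_{s_i}(x,\cdot)$ on $B_i$. For $i<j$, the semigroup property gives
$$|B_j|\,\mu_j\ge\mu_i\int_{B_i\cap\{p_{s_i}(x,\cdot)\ge\mu_i\}}\ \int_{B_j\cap\{p_{s_j}(x,\cdot)\le\mu_j\}}p_{s_j-s_i}.$$
We estimate the double integral by Lemma 7 in two ways. Its hypotheses hold if $\delta$ is small enough.

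A *short step* uses $z=z_{I_i}$ and $r=R=3r_i$. Since $W(z,48r_i)\le48\delta$, it gives $\mu_{i+1}\ge c\mu_i$.

If $I_i$ is initial and $i<0$, then $s_i=r_i^2$ and $0\in3I_i$. Hence, by (2),
$$B_i\subset B(x,2r_i),\qquad W(x;r_i,48r_i)\le C\delta.\tag{21}$$
A *long step* joins two initial intervals with $i<j<0$ and $W(x;r_i,r_j)\le\delta$. With $z=x$, $r=2r_i$ and $R=2r_j$, it gives $r_j^n\mu_j\ge cr_i^n\mu_i$. Similarly, for initial intervals with $0\le i<j$ and $W(y;r_j,r_i)\le\delta$, the choice $z=y$, $r=2r_j$, $R=2r_i$ gives $\mu_j\ge c\mu_i$.

Since $x\in\Omega$ and $V$ is bounded near $x$, (7) gives $r_i^n\mu_i\ge c$ for all very negative $i$. Split $(0,\sqrt t)$ into at most $Ck$ ranges, each with Wiener integral at $x$ at most $\delta$. This is possible by (20). Use one long step from the first to the last initial interval whose $r_i$ lies in a given range, and use short steps elsewhere. This takes at most $Ck$ steps, so
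$$r_i^n\mu_i\ge e^{-Ck}\qquad(i\le0).\tag{22}$$

In particular, $\mu_0\ge t^{-n/2}e^{-Ck}$. The same procedure on the second half gives $\mu_j\ge t^{-n/2}e^{-Ck}$ for all $j\ge0$. For large $j$, (7) gives $p_{t-s_j}(\cdot,y)\ge cr_j^{-n}$ on $B_j$. Therefore $p_t(x,y)\ge c\mu_j$, as required. $\Box$

## 5. Green's function of a multi-dimensional domain

In this section and the next, $R=|x-y|>0$ and $d=d(x,y)$. We may assume that $x$ and $y$ lie in one component of $\Omega$, since otherwise $G=0$ and $d=\infty$. As $S_t\ge\max\{2d,R^2/t\}$, Theorem 1 gives
$$p_t(x,y)\le Ct^{-n/2}e^{-cd-cR^2/t}.\tag{23}$$

**Lemma 8.** *Let $\gamma\subset\Omega$ join $x$ to $y$. Let $k\ge1+\int_\gamma m$ and $t_0=|\gamma|^2/k$. Then $p_t(x,y)\ge t^{-n/2}e^{-Ck}$ for $t\in[t_0,2t_0]$. The same bound holds for $t\in[3s,4s]$, for all but at most $Ck$ of the numbers $s=2^{-j}t_0\ge R^2$, $j\ge0$.*

**Proof.** For $t\in[t_0,2t_0]$, Lemma 5 with $\theta=2$ gives $S_t\le Ck$. The first assertion follows from (18).

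Next, run the proof of the lower bound at $t=t_0$ for a curve of action at most $Ck$, and for its reversal. With at most $Ck$ exceptions, the interval $[s,2s]$ stays undivided in both partitions. For such $s\ge R^2$, (21) and (22) show that $p_s(x,\cdot)$ and $p_s(y,\cdot)$ are each at least $s^{-n/2}e^{-Ck}$ on half of a ball of radius $\sqrt s$ inside $B(x,3\sqrt s)$. Connect these two sets by Lemma 7, with centre $x$, both radii $3\sqrt s$, and any time in $[s,2s]$. $\Box$

To describe also the case in which $G$ is close to $\Gamma$, put
$$w=\int_0^\infty\big(\kappa(x,r)+\kappa(y,r)\big)\min\{1,R/r\}^{n-2}\,\frac{dr}r.$$

**Theorem 2.** *Let $n\ge3$. For all distinct $x,y\in\Omega$,*
$$\log\frac{\Gamma(x,y)}{G(x,y)}\asymp\begin{cases}d&\text{if }d\ge1,\\ w&\text{if }d<1.\end{cases}$$
*If $n=3$, then $\log(\Gamma/G)\asymp d$ in both cases.*

**Proof.** By (5), $\Gamma\asymp R^{2-n}$. We establish three estimates:
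$$ce^{-Cd}\le G/\Gamma\le Ce^{-cd},\tag{24}$$
$$1-G/\Gamma\asymp\min\{1,w\},\tag{25}$$
$$c\min\{1,d\}^{n-2}\le w\le Cd.\tag{26}$$

*Estimate (24).* The upper bound follows by integrating (23). For the lower bound, apply Lemma 8 to an almost shortest curve with $k=d+2$. If $t_0\le R^2e^{C'k}$, where $C'$ is a large constant, integrate over $[t_0,2t_0]$. Otherwise there is a non-exceptional $s\in[R^2,R^2e^{C'k}]$, and we integrate over $[3s,4s]$.

*Estimate (25).* The strong Markov property gives
$$\Gamma(x,y)-G(x,y)=E_x[\Gamma(X_\zeta,y);\ \zeta<\infty].\tag{27}$$
We have $\Gamma(a,y)\ge c\sum_{j\ge1}(4^jR)^{2-n}1_{\{|a-x|\le4^jR\}}$. So (12) yields
$$1-G/\Gamma\ge c\sum_{j\ge0}4^{j(2-n)}\min\{1,W(x,4^jR)\}.$$
Adding the same bound for $y$ and using $\kappa\le1$, we get the lower bound in (25).

For the upper bound, let $f(a)$ be the probability of ever being killed when killing is switched off outside $\bar B(x,r)$. Let $F_s$ be the supremum of $f$ on $\partial B(x,s)$. Since $f(x)\ge E_xf(X_{\tau(x,2r)})$ and $f$ is $X$-harmonic outside $\bar B(x,r)$, Harnack's inequality gives $F_{2r}\le Cf(x)$.

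For $\theta>2$, the process returns from $\partial B(x,\theta r)$ to $\bar B(x,2r)$ with probability at most $C\theta^{2-n}$. Thus $F_{\theta r}\le f(x)/2$ for a large constant $\theta$. As $f(x)\le P_x(\zeta\le\tau(x,\theta r))+F_{\theta r}$, we conclude from (12) that
$$f(x)\le CW(x,8\theta r).\tag{28}$$

Let $G'$ and $G''$ correspond to killing only in the half-spaces $\{|a-x|\le|a-y|\}$ and $\{|a-y|\le|a-x|\}$ respectively. By (8), $\Gamma-G\le(\Gamma-G')+(\Gamma-G'')$. In the first half-space, $\Gamma(a,y)\le C(R+|a-x|)^{2-n}$. Applying (27) to $G'$, and then (28), we get
$$\Gamma-G'\le C\sum_{j\ge0}(2^jR)^{2-n}W(x,2^{j+3}\theta R)\le CR^{2-n}w.$$
By symmetry the same holds for $G''$. This proves (25).

*Estimate (26).* The upper bound follows from Lemma 1(iv). For the lower bound we may assume that $w$ is small. Take a grid whose largest cubes have side $2R$. By (2), all cubes containing $x$ or $y$ are good. They provide a chain which ascends from $x$ and descends to $y$. By Lemma 3 and (15), for every $\theta\ge1$,
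$$d\le C\big(\widetilde W(x,R)+\widetilde W(y,R)\big)\le C(\theta^{n-3}w+1/\theta).$$
Optimizing in $\theta$ gives $d\le Cw^{1/(n-2)}$.

*Conclusion.* If $d<1$, then $G/\Gamma\ge c$ by (24). Hence $\log(\Gamma/G)\asymp1-G/\Gamma\asymp w$, and for $n=3$ we have $w\asymp d$ by (26). If $d\ge1$, then (25) and (26) give $\log(\Gamma/G)\ge c$. Together with (24), this gives $\log(\Gamma/G)\asymp d$. $\Box$

## 6. Green's function of a planar domain

In the plane there is no positive fundamental solution. Its place is taken by the quantity
$$\lambda=\lambda(x,R)=\inf_{r\ge R}\Big\{\log\frac rR+\frac1{\kappa(x,r)}\Big\}\ge1.$$
It is finite unless $\kappa$ vanishes identically, a case which we exclude.

**Theorem 3.** *Let $n=2$. For all distinct $x,y\in\Omega$,*
$$c\,\lambda\,e^{-Cd}\le G(x,y)\le C\,\lambda\,e^{-cd}.$$

**Proof.** *The upper bound.* Choose $r\ge R$ with $\log(r/R)\le2\lambda$ and $\kappa(x,r)\ge1/(2\lambda)$. For $s\ge8r$, let $U$ be the probability that $X$ reaches $\partial B(x,s)$ before $\bar B(x,r)$. Its energy $\mathcal E=\int A\nabla U\cdot\nabla U$ is at most $C/\log(s/r)$.

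Let $\mu$ be the minimum of $U$ on $\partial B(x,4r)$. The energy of $\min\{U,\mu\}$ equals $\mu\mathcal E$ and is at least $c\mu^2$. By Harnack's inequality, $U\le C/\log(s/r)$ on that circle.

Let $F$ be the supremum of $P_a(\zeta>\tau(x,s))$ over $a\in\bar B(x,r)$. By (9), $F\le(1-c/\lambda)F+C/\log(s/r)$, so $F\le C\lambda/\log(s/r)$. Taking $s=r^{1/2}t^{1/4}$ and using (6), we find
$$P_a(\zeta>t)\le C\big(1+\lambda^{-1}\log_+(t/r^2)\big)^{-1},\qquad a=x,y.$$

Also $p_t(x,y)\le Ct^{-1}P_x(\zeta>t/3)P_y(\zeta>t/3)$. A weighted geometric mean of this bound and (23) gives
$$p_t(x,y)\le Ct^{-1}e^{-cd-cR^2/t}\big(1+\lambda^{-1}\log_+(t/r^2)\big)^{-3/2}.$$
The integral over $t$ is at most $C\lambda e^{-cd}$.

*The lower bound.* Take $k=d+2$ and a curve $\gamma$ as in Lemma 8. That lemma gives $G\ge e^{-Ck}$. This suffices unless $\lambda\ge C'k^2$ with a large constant $C'$, which we now assume. By the definition of $\lambda$,
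$$\kappa(x,s)\le2/\lambda\qquad(R\le s\le Re^{\lambda/2}).$$

Choose $z\in\gamma\cap\bar B(x,R)$ with $m(z)\le k/R$. For $s\le R$, (2) gives
$$\kappa(z,s)\le C\min\{ks/R,\ R^2/(s^2\lambda)\}\le C(k^2/\lambda)^{1/3}.$$
For $R\le s\le Re^{\lambda/2}/2$ it gives $\kappa(z,s)\le8/\lambda$. Thus, in a grid with $D=Re^{\lambda/4}$, all cubes containing $z$ are good, and $\widetilde W(z,D)\le Ck$.

Lemma 3 provides a curve from $z$ of length at least $cD$ along which $\int m\le Ck$. Insert this curve and its reversal into $\gamma$. Apply Lemma 8 to the new curve, with $Ck$ in place of $k$. Now $t_0\ge cR^2e^{\lambda/2}/k$, so there are at least $c\lambda$ non-exceptional values of $s$. The intervals $[3s,4s]$ are disjoint, and each contributes at least $e^{-Ck}$ to $G$. $\Box$

## 7. Corollaries

Littman, Stampacchia and Weinberger [3] showed that uniformly elliptic operators in divergence form have the same regular boundary points, and comparable Green's functions away from the boundary. The first corollary carries the comparison up to the boundary.

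**Corollary 1.** *Let two operators have the same $\Omega$ and $V$, and matrices $A_1,A_2$ with ellipticity constant $\Lambda$. Then, for all $x,y\in\Omega$ and $t>0$,*
$$c\big(t^{n/2}p_t^{(1)}\big)^C\le t^{n/2}p_t^{(2)}\le C\big(t^{n/2}p_t^{(1)}\big)^c.$$
*If $n\ge3$ and $x\ne y$, then $(G_1/\Gamma_1)^C\le G_2/\Gamma_2\le(G_1/\Gamma_1)^c$.*

**Proof.** The quantities $S_t$, $d$ and $w$ in Theorems 1 and 2 do not depend on the matrix. $\Box$

**Corollary 2.** *Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a domain, with $\kappa\not\equiv0$ if $n=2$. Let $x_0\in\partial\Omega$ and $y\in\Omega$. Then $G(x,y)=O(|x-x_0|^\beta)$ as $x\to x_0$, for some $\beta>0$, if and only if*
$$\liminf_{\Omega\ni x\to x_0}\frac{d(x,y)}{\log(1/|x-x_0|)}>0.$$
*In particular, this property does not depend on $A$.*

**Proof.** For $x$ near $x_0$, the factors $\Gamma$ in (24) and $\lambda$ in Theorem 3 stay between positive constants. $\Box$

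We close with a cloud of holes, for which the distance can be computed. The holes may be comparable in size to their spacing.

**Corollary 3.** *Let the points $O_j\in\mathbb R^3$ be at mutual distances at least $l$, and suppose that $\xi(z)=\min_j|z-O_j|\le2l$ for all $z$. Let $\varepsilon\le l/4$, and let $G$ be Green's function of $-\Delta$ outside the balls $\bar B(O_j,\varepsilon)$. If $\xi(x),\xi(y)\ge2\varepsilon$ and $|x-y|\ge l$, then*
$$\log\frac1{4\pi|x-y|\,G(x,y)}\asymp\frac\varepsilon{\xi(x)}+\frac\varepsilon{\xi(y)}+|x-y|\sqrt{\frac\varepsilon{l^3}}.$$

**Proof.** We have $\kappa(z,r)=0$ for $r<\xi(z)-\varepsilon$. Cut-off functions around the holes give $\kappa(z,r)\le C(\varepsilon/r+\varepsilon r^2/l^3)$. The nearest hole gives $\kappa(z,r)\ge c\varepsilon/r$ for $r\ge4\xi(z)$. Summing (3) over balls of radius $8l$ then gives $\kappa(z,r)\ge c\min\{1,\varepsilon r^2/l^3\}$ for $r\ge Cl$. Hence
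$$m\ge c\big(\varepsilon/\xi^2+\sqrt{\varepsilon/l^3}\big)\quad\text{in }\Omega,$$
and the reverse inequality, with another constant, holds where $\xi\ge2\varepsilon$.

The lower bound for $d$ follows by integrating along any curve. For the upper bound, leave the disjoint balls $B(O_j,l/2)$ radially from $x$ and $y$, if these points lie in them. Then follow a straight segment, going round those balls on their boundaries. Theorem 2 completes the proof. $\Box$
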